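\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\Z}{\mathbf Z}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\q}{$\quad\bullet$}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Connecting close tuples of commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two close Hermitian matrices are joined by a short segment. For commuting
tuples the segment usually destroys commutativity, and one has to look for
another path. The local connectivity problem, studied by Loring and Vides,
asks whether a small path of commuting tuples can always be found, with
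estimates independent of the size of the matrices.

We show that for Hermitian $m$-tuples this is so exactly when $m\le3$, and
that the length of the path can then be bounded by a universal multiple of
the distance between its ends. For unitary $m$-tuples it is so exactly when
$m\le2$. More generally, for a compact polyhedron $X$ the spaces of matrix
representations of $C(X)$ are uniformly locally path connected if and only
if $\dim X\le3$ and $H_3(X;\Z)=0$. Under the same condition they are
uniformly locally $k$-connected for every $k$.

The proof interlaces the spectral projections of two close tuples. Between
neighboring projections there appears an almost commuting tuple with one
variable less, and the problem reduces to making it commute.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $X$ be a compact metric space and let $R_n(X)$ be the set of unital
$*$-homomorphisms $\f:C(X)\to M_n$. Such a representation is given by a
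finite subset of $X$, its spectrum, and by an orthogonal decomposition of
$\mathbf C^n$ indexed by this subset. For $V\subset X$ we write $\f(1_V)$ for
the corresponding spectral projection. If $X$ is the cube $[-1,1]^m$, the
torus $\mathbf T^m$ or the polydisk, then $R_n(X)$ is the set of commuting
$m$-tuples of Hermitian contractions, of unitaries or of normal contractions
respectively.

For unital positive linear maps $\alpha,\beta:C(X)\to M_n$ put
$$
\dist(\alpha,\beta)=\sup_f\norm{\alpha(f)-\beta(f)},
$$
where $f$ runs over the real $1$-Lipschitz functions and the norm is the
operator norm. These functions span a dense subspace and form a compact set
modulo constants. So for sequences of maps into matrix algebras of arbitrary
sizes we have
\begin{equation}\label{conv}
\dist(\alpha_\nu,\beta_\nu)\to0\iff
\norm{\alpha_\nu(f)-\beta_\nu(f)}\to0\ \text{ for all } f\in C(X).
\end{equation}
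In particular, for a continuous map $g$ of compact metric spaces the induced
map $g_*$ of representations is uniformly continuous, uniformly in $n$. If
$g:X\to X$ moves points by at most $\e$, then $\dist(g_*\f,\f)\le\e$. For a
closed subset $X'\subset X$ the inclusion $R_n(X')\subset R_n(X)$ is
isometric.

\begin{dfn}
Let $k\ge0$.
\begin{enumerate}
\item The space $X$ has property $(LC_k)$ if for every $\e>0$ there is
$\delta>0$ such that for all $n$, all $\psi\in R_n(X)$ and all $0\le j\le k$
every continuous map of the sphere $S^j$ into the $\delta$-ball of $R_n(X)$
about $\psi$ is null-homotopic in the $\e$-ball about $\psi$.
\item The space $X$ has property $(F_k)$ if for every $\e>0$ there is
$\delta>0$ for which the following holds. Let $Y$ be a compact polyhedron of
dimension at most $k$, let $n$ be arbitrary, and let $\alpha_y:C(X)\to M_n$,
$y\in Y$, be a continuous family of unital positive maps with
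$\dist(\alpha_y,R_n(X))<\delta$ for all $y$. Then there is a continuous
family $\f_y\in R_n(X)$ with $\dist(\alpha_y,\f_y)<\e$ for all $y$.
\end{enumerate}
\end{dfn}

\noindent
By (\ref{conv}) these properties do not depend on the metric of $X$.
Property $(LC_0)$ says that close representations are joined by small paths.
Property $(F_k)$ says that a family which can be corrected at each point can
be corrected continuously.

\medskip\noindent
Section \ref{known} describes the problem and recalls the known theorems that
we use.

\smallskip\noindent
In section \ref{triples} we join two commuting Hermitian triples $A$ and $B$
by a path of commuting triples of length at most $C\norm{A-B}$. We make no
attempt to find a good value of $C$.

\smallskip\noindent
Section \ref{poly} contains the main theorem: a compact polyhedron has
property $(LC_0)$ if and only if it has dimension at most three and carries
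no nonzero $3$-cycle, and then it has all the properties $(LC_k)$ and
$(F_k)$. The examples which prove necessity are constructed in section
\ref{example}. Spaces other than polyhedra are not treated here.

\section{Local connectivity of sets of commuting matrices}\label{known}

Paths of normal matrices, i.e. of commuting Hermitian pairs, were introduced
into perturbation theory by Bhatia and Holbrook \cite{bh}. In $C^*$-algebra
theory small paths of homomorphisms come from the homotopy lemma of Bratteli,
Elliott, Evans and Kishimoto \cite{beek}, which concerns $X=S^1$. Lin
\cite{lin2} extended it to other spaces. His constants are universal when
$\dim X\le1$, but in higher dimensions they depend on the distribution of the
spectrum.

Loring and Vides \cite{lv} studied property $(LC_0)$ for commuting tuples of
arbitrary length. They obtained small paths with estimates depending on $n$,
and also uniform estimates after lifting the tuples to larger matrices. In
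\cite{v1,v2} it is asserted that $(LC_0)$ holds for $m$-tuples of commuting
normal contractions for every $m$. We shall see that this assertion fails for
$m\ge2$. So we are led to the following question.

\medskip\noindent
{\bf Problem.} Which compact polyhedra, and in particular which cubes and
tori, have property $(LC_0)$?

\medskip\noindent
The related question of when almost representations of $C(X)$ are close to
representations has been answered. For the square this is Lin's theorem
\cite{lin1}, for the three-dimensional cube it is false \cite{dav}, and
Enders and Shulman \cite{es} showed that for finite-dimensional $X$ it holds
exactly when $\dim X\le2$ and $H^2(X;\mathbf Q)=0$. Our answer has the same
form, one dimension higher. We need two results from this circle. The first
is the sharp form of Lin's theorem, due to Kachkovskiy and Safarov \cite{ks}.

\begin{thm}\label{KS}
There is a constant $C_0$ such that for any $n$ and any Hermitian
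$x_1,x_2\in M_n$ there are commuting Hermitian $x_1',x_2'\in M_n$ with
$\norm{x_i-x_i'}\le C_0\norm{[x_1,x_2]}^{1/2}$.
\end{thm}

To state the second one, put $\mathcal M=\prod M_{n_\nu}/\bigoplus M_{n_\nu}$.
The ranks of projections define a homomorphism from $K_0(\mathcal M)$ to the
torsion-free group $G=\prod\Z/\bigoplus\Z$. If $P$ is a compact polyhedron of
dimension at most two, the first Chern class identifies $H^2(P;\Z)$ with the
group of classes in $K^0(P)$ having virtual rank zero everywhere. So a
$*$-homomorphism $\beta:C(P)\to\mathcal M$, not necessarily unital, defines a
homomorphism
$$
\ind\beta:H^2(P;\Z)\to G.
$$
This index is natural in $P$ and additive under orthogonal sums. It vanishes
if $\beta$ lifts to a $*$-homomorphism into $\prod M_{n_\nu}$. For the sphere
the converse was proved by Loring \cite{lor}, see also \cite{elp,hl}.

\begin{thm}\label{sphere}
A unital $*$-homomorphism $\beta:C(S^2)\to\mathcal M$ with $\ind\beta=0$ lifts
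to a unital $*$-homomorphism $C(S^2)\to\prod M_{n_\nu}$.
\end{thm}

Finally, let $X$ be a connected compact polyhedron with a base point. Adding
the evaluation at this point embeds $R_n(X)$ into $R_{n+1}(X)$. Denote the
union by $R_\infty(X)$. The following theorem of Segal \cite{seg}, see also
\cite{dn}, will be used only to transfer our example from $S^3$ to other
polyhedra.

\begin{thm}\label{segal}
The homotopy groups of $R_\infty(X)$ are naturally isomorphic to the reduced
connective $K$-homology groups of $X$. In particular, there is a natural
epimorphism $\pi_3(R_\infty(X))\to H_3(X;\Z)$. For $X=S^3$ it is an
isomorphism and sends the class of $S^3=R_1(S^3)$ to the fundamental class.
\end{thm}

\section{On close commuting triples}\label{triples}

For a tuple $A=(A_1,\dots,A_m)$ of matrices put $\norm A=\max_i\norm{A_i}$.
Lengths of paths are measured in this norm.

\begin{thm}\label{length}
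There is a constant $C$ such that for $m\le3$ and for every $n$ any two
commuting $m$-tuples $A$, $B$ of Hermitian $n\times n$ matrices are joined by
a path of commuting Hermitian $m$-tuples of length at most $C\norm{A-B}$.
\end{thm}

\noindent
{\bf Proof.} For $m=1$ take the segment. Let $m$ be $2$ or $3$, and assume the
statement for $m-1$. By scaling we may suppose that $\norm{A-B}=1$. Write
$A=(a,A')$ and $B=(b,B')$, where $a$ and $b$ are the first components. Below
$x$ is any component of $A$ and $y$ is the corresponding component of $B$.
The symbol $O(1)$ means a bound by an absolute constant.

We cut the spectra into intervals, discard the matrix blocks far from the
diagonal, and deform inside the remaining blocks. This scheme was used for
almost commuting operators in \cite{dav,man}. Here the cuts are made
alternately in the spectrum of $a$ and in that of $b$.

Let $L\ge16$ be an absolute constant, to be fixed later. For $j\in\Z$ put
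$$
P_j=1_{[2jL,\infty)}(a),\qquad Q_j=1_{[(2j+1)L,\infty)}(b),
$$
$$
e_j=P_j-P_{j+1},\qquad g_j=Q_{j-1}-Q_j .
$$
The projections $P_j$ commute with $A$, and the projections $Q_j$ commute
with $B$.

\subsection*{Interlacing the projections}

By the Davis--Kahan inequality \cite{dk},
$$
\norm{(1-P_j)Q_j}\le1/L,\qquad\norm{P_{j+1}(1-Q_j)}\le1/L.
$$
Hence the Hermitian matrix $N_j=P_{j+1}+e_jQ_je_j$ is within $4/L$ of $Q_j$.
Put $\widehat Q_j=1_{(1/2,\infty)}(N_j)$. Then
\begin{equation}\label{inter}
P_{j+1}\le\widehat Q_j\le P_j,\qquad\|\widehat Q_j-Q_j\|\le8/L.
\end{equation}
We have $\norm{[N_j,x]}\le\norm{[Q_j,x-y]}\le2$. The two parts of the
spectrum of $N_j$ lie in intervals at distance at least $1/2$, so
\begin{equation}\label{comm}
\|[\widehat Q_j,x]\|\le4.
\end{equation}
The projections $\widehat g_j=\widehat Q_{j-1}-\widehat Q_j$ have sum $1$ and
satisfy $\widehat g_j\le e_{j-1}+e_j$.

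\subsection*{Rotating the second tuple}

Put $T=\sum_j\widehat g_jg_j$. Summing over even and odd $j$ separately we
see that
\begin{equation}\label{evenodd}
\Bigl\|\sum_jT_j\Bigr\|\le2\max_j\norm{T_j}\quad\text{whenever}\quad
T_j=(e_{j-1}+e_j)T_jg_j .
\end{equation}
Fix a Schwartz function $\kappa$ with integral $1$ such that
$\int\kappa(t)e^{ist}dt=0$ for $|s|\ge1$, and put
$$
V=\int\kappa(t)\,e^{ita/L}e^{-itb/L}\,dt .
$$
Then $\norm{V-1}\le c/L$, where $c=\int|t\kappa(t)|\,dt$. The matrix element
of $V$ between eigenvectors of $a$ and $b$ vanishes if their eigenvalues
differ by at least $L$. Therefore $Vg_j=(e_{j-1}+e_j)Vg_j$. Write
$$
T-1=\sum_j\widehat g_j(1-V)g_j+\sum_j(\widehat g_j-1)Vg_j+(V-1).
$$
The first sum has norm at most $c/L$. To the second one we apply
(\ref{evenodd}) and (\ref{inter}). This gives $\norm{T-1}\le(32+4c)/L$. Fix
$L$ so that this number is less than $1/100$.

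Further, $xT-Ty=\sum_j(x\widehat g_j-\widehat g_jy)g_j$. By (\ref{comm}) each
summand has norm at most $9$, and (\ref{evenodd}) applies. Hence
$\norm{[T,y]}\le19$.

Let $W=T(T^*T)^{-1/2}=e^{iH}$, with the principal value of the logarithm. As
$Tg_j=\widehat g_jT$, we have $Wg_jW^*=\widehat g_j$. The power series for
$(T^*T)^{-1/2}$ and for $\log W$ show that $\norm{[H,y]}=O(1)$. So the path
$e^{itH}Be^{-itH}$, $0\le t\le1$, has length $O(1)$. It ends at a commuting
tuple
$$
\widehat B=(\widehat b,\widehat B')=WBW^*
$$
which commutes with all $\widehat g_j$ and satisfies $\|\widehat B-A\|=O(1)$.

\subsection*{The intermediate tuple}

Put $p_{2j}=P_j-\widehat Q_j$ and $p_{2j+1}=\widehat Q_j-P_{j+1}$. These are
mutually orthogonal projections, and
$$
e_j=p_{2j}+p_{2j+1},\qquad\widehat g_j=p_{2j-1}+p_{2j}.
$$
Since $A'$ commutes with all $e_j$, it follows from (\ref{comm}) that
$\|A'-\sum_ip_iA'p_i\|\le4$. If $m=3$ and $A'=(x_1,x_2)$, then for $p=p_i$ we
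have
$$
[px_1p,px_2p]=px_2(1-p)x_1p-px_1(1-p)x_2p,
$$
and the norm of this commutator is at most $32$. In this case apply Theorem
\ref{KS} in the range of each $p_i$. For $m=2$ no correction is needed. We
get a commuting Hermitian $(m-1)$-tuple $D$ which commutes with all $p_i$ and
satisfies
$$
\norm{D-A'}=O(1),\qquad\|D-\widehat B'\|=O(1).
$$

\subsection*{Assembling the path}

Put $a_0=\sum_j(2j+1)L\,e_j$ and $b_0=\sum_j2jL\,\widehat g_j$. The norms of
$a-a_0$, $a_0-b_0$ and $b_0-\widehat b$ are at most $L$. Consider the chain
$$
(a,A')\to(a_0,A')\to(a_0,D)\to(b_0,D)\to(b_0,\widehat B')
\to(\widehat b,\widehat B').
$$
For the first, third and fifth arrows take segments. They consist of
commuting tuples. For the second arrow apply the inductive hypothesis in the
range of each $e_j$, where $a_0$ is a scalar. Run the resulting paths
simultaneously, each at constant speed. Their direct sum has length $O(1)$.
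For the fourth arrow do the same in the ranges of the $\widehat g_j$.
Together with the path from $\widehat B$ to $B$ this gives a path of length
$O(1)$.\q

\bigskip\noindent
The restriction $m\le3$ was needed for the construction of $D$. For $m=4$
the compressions $p_iA'p_i$ are almost commuting triples, and they may have a
nonzero index. The example of section \ref{example} is built from such
triples.

\section{Connecting representations of $C(X)$ for a polyhedron $X$}
\label{poly}

\begin{thm}\label{main}
For a compact polyhedron $X$ the following conditions are equivalent:
\begin{enumerate}
\item[{\rm(i)}] $X$ has property $(LC_0)$;
\item[{\rm(ii)}] $X$ has property $(LC_k)$ for every $k$;
\item[{\rm(iii)}] $X$ has property $(F_1)$;
\item[{\rm(iv)}] $X$ has property $(F_k)$ for every $k$;
\item[{\rm(v)}] $\dim X\le3$ and $H_3(X;\Z)=0$.
\end{enumerate}
\end{thm}

\noindent
{\bf Proof.} Obviously (ii) implies (i) and (iv) implies (iii). Each of (i)
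and (iii) implies (v) by Proposition \ref{general} below.

To deduce (iv) from (ii), triangulate $Y$ so that $\alpha_y$ varies by less
than $\delta$ on each simplex. Choose representations $\delta$-close to
$\alpha_y$ at the vertices, and extend over the skeleta using $(LC_k)$. There
are at most $k$ steps. After each of them the error tends to zero with
$\delta$, uniformly in $n$ and $Y$.

It remains to show that (v) implies $(LC_k)$. Fix $k$ and use induction on
$m=\dim X$. Let first $m=0$. If $\f$ is close to $\psi$, then the unitary
part $u$ of $\sum_{x\in X}\f(1_{\{x\}})\psi(1_{\{x\}})$ is close to $1$ and
depends continuously on $\f$. We have $\f=u\psi u^*$, and the paths
$u^t\psi u^{-t}$ give the required contraction.

Now let $1\le m\le3$ and $\e>0$. Fix a triangulation of $X$ with simplices of
diameter less than $\e/4$. Let $Z$ be its $(m-1)$-skeleton, let $\Sigma$ be
the disjoint union of the boundaries of the $m$-simplices, and let
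$\iota:\Sigma\to Z$ be the natural map. Denote by $Z'$ the union of $Z$ with
the barycenters of the $m$-simplices. The polyhedra $\Sigma$ and $Z'$ have
dimension $m-1\le2$, so by induction they have property $(LC_k)$.

Regard each $m$-simplex as a cone with the vertex at its barycenter. Let
$r:X\to[0,1]$ be the cone coordinate, equal to $0$ on $Z$ and to $1$ at the
barycenters. Then $\{0<r<1\}=\Sigma\times(0,1)$. We identify $\Sigma$ with
the subset $\{r=1/2\}$ of $X$. Monotone changes of the coordinate $r$ give
continuous maps $c,c^+,c^-:X\to X$ such that
\begin{itemize}
\item $c$ collapses $\{1/4\le r\le3/4\}$ onto $\Sigma$,
\item $c^+$ collapses $\{r\ge1/2\}$ onto the barycenters,
\item $c^-$ collapses $\{r\le1/2\}$ onto $Z$.
\end{itemize}
Each of these maps is homotopic to the identity through maps preserving all
simplices.

Fix $\psi\in R_n(X)$ and put $Q=\psi(1_{\{r\ge1/2\}})$. The numbers $\delta$
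below will not depend on $n$ and $\psi$. Choose continuous functions
$p,q:X\to[0,1]$ such that $p=0$ for $r\le1/2$, $p=1$ for $r\ge2/3$, $q=0$ for
$r\ge1/2$ and $q=1$ for $r\le1/3$. Put $h=(1-p-q)^{1/2}$, and for
$\f\in R_n(X)$ put
$$
N(\f)=\f(p)+\f(h)Q\f(h).
$$
Then $N(\psi)=Q$. So for $\f$ close to $\psi$ the projection
$Q(\f)=1_{(1/2,\infty)}(N(\f))$ depends continuously on $\f$, and
$\norm{Q(\f)-Q}$ tends to zero with $\dist(\f,\psi)$, uniformly in $n$ and
$\psi$. As $h$ vanishes outside $\{1/3<r<2/3\}$, we have
\begin{equation}\label{sandwich}
\f(1_{\{r\ge2/3\}})\le Q(\f)\le\f(1_{\{r>1/3\}}).
\end{equation}

Given $s^-\in[1/4,1/3]$ and $s^+\in[2/3,3/4]$, put
\begin{equation}\label{shell}
E=\f(1_{\{s^-<r<s^+\}}),\qquad E^+=EQ(\f),\qquad E^-=E-E^+ .
\end{equation}
By (\ref{sandwich}) the projections $E$ and $Q(\f)$ commute, so $E^\pm$ are
projections. The restriction of $c_*\f$ to the range of $E$ is a
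representation of $C(\Sigma)$. Denote it by $\theta$. We need two lemmas.

\begin{lem}\label{point}
For every $\eta>0$ there is $\delta>0$ with the following property. If
$\dist(\f,\psi)<\delta$, then for any choice of $s^\pm$ there is a
representation $\theta'$ of $C(\Sigma)$ on the range of $E$ which commutes
with $E^\pm$ and satisfies $\dist(\theta,\theta')<\eta$.
\end{lem}

\noindent
{\bf Proof.} Take any sequence of such data with
$\dist(\f_\nu,\psi_\nu)\to0$. We omit the index $\nu$. Since $Q$ commutes
with $\psi$, we have $\norm{[\theta(f),E^\pm]}\to0$ for all
$f\in C(\Sigma)$. So the compressions $E^\pm\theta E^\pm$ define
$*$-homomorphisms $\beta^\pm:C(\Sigma)\to\mathcal M$. It is enough to lift
them to unital $*$-homomorphisms into $\prod E^\pm M_{n_\nu}E^\pm$.

For $m=1$ the space $\Sigma$ is finite, and for $m=2$ it is a disjoint union
of circles. Then the lifts exist, since one only has to lift orthogonal
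projections and unitaries.

Let $m=3$. For $f\in C(Z)$ choose $\tilde f\in C(X)$ which agrees on
$\{r\le3/4\}$ with the composition of $f$ and the radial retraction onto $Z$.
By (\ref{sandwich}),
$$
(1-Q(\f))\,\f(\tilde f)=\f(1_{\{r\le s^-\}})\,\f(\tilde f)
+E^-\theta(f\circ\iota).
$$
In $\mathcal M$ the left hand side equals $(1-Q)\psi(\tilde f)$. For every
$\nu$ this expression is a $*$-homomorphism in $f$, and so is the first term
on the right. Both have index zero. Therefore $\ind\beta^-$ vanishes on the
image of
$$
\iota^*:H^2(Z;\Z)\to H^2(\Sigma;\Z).
$$
The group $H^2(\Sigma;\Z)$ is the group of simplicial $3$-cochains of $X$,
and this image is the group of coboundaries. So the cokernel of $\iota^*$ is
$H^3(X;\Z)$, which is finite because $H_3(X;\Z)=0$. Since $G$ has no torsion,
$\ind\beta^-=0$. The sum $\beta^++\beta^-$ is lifted by $\theta$, hence
$\ind\beta^+=0$ too. Now lift the projections corresponding to the components
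of $\Sigma$ and apply Theorem \ref{sphere} to each component.\q

\begin{lem}\label{family}
For every $\eta>0$ there is $\delta>0$ with the following property. Let
$\f_y$, $y\in S^j$, $j\le k$, be a continuous family in the $\delta$-ball
about $\psi$, and let $Q_y=Q(\f_y)$. Then there is a homotopy
$\f_{y,t}\in R_n(X)$, $0\le t\le1$, such that
\begin{enumerate}
\item $\f_{y,0}=c_*\f_y$ and $\dist(\f_{y,t},c_*\f_y)<\eta$ for all $y,t$;
\item $\f_{y,1}$ commutes with $Q_y$;
\item the restrictions of $\f_{y,1}$ to the ranges of $Q_y$ and of $1-Q_y$
have spectra in $\{r\ge1/2\}$ and in $\{r\le1/2\}$ respectively.
\end{enumerate}
\end{lem}

\noindent
{\bf Proof.} Put $\eta_k=\eta$. Using $(LC_k)$ for $\Sigma$, choose for
$i=k,\dots,0$ positive numbers $\eta_i'$ and $\eta_{i-1}$ with
$$
3\eta_{i-1}\le\eta_i',\qquad4\eta_{i-1}\le\eta_i,
$$
so that the following holds for representations of $C(\Sigma)$ of any size. A
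sphere of dimension at most $k$ in an $\eta_i'$-ball contracts in the
concentric ball of radius $\eta_i/2$, and such a sphere in a
$3\eta_{i-1}$-ball contracts in the concentric ball of radius $\eta_i'$. Take
$\delta$ from Lemma \ref{point} for $\eta_{-1}$.

Cover $S^j$ by finitely many open sets $U$, each provided with numbers
$s^-_U\in[1/4,1/3]$ and $s^+_U\in[2/3,3/4]$ which are not eigenvalues of
$\f_y(r)$ for any $y\in\overline U$. Triangulate $S^j$ so that the closed
star of every vertex $v$ lies in one of these sets, say $U(v)$. For a simplex
$\tau$ put
$$
s^-_\tau=\min_{v\in\tau}s^-_{U(v)},\qquad
s^+_\tau=\max_{v\in\tau}s^+_{U(v)} .
$$
With these numbers (\ref{shell}) gives projections $E_\tau(y)$,
$E^\pm_\tau(y)$ and representations $\theta_{\tau,y}$, all continuous in
$y\in\tau$.

Only finitely many pairs $(s^-_U,s^+_{U'})$ can occur, and the corresponding
objects are uniformly continuous on $\overline U\cap\overline{U'}$. So we may
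suppose the triangulation to be so fine that over each $\tau$ the ranges of
$E^\pm_\tau(y)$ are identified with two fixed spaces, by unitaries continuous
in $y$, in such a way that $\theta_{\tau,y}$ varies by less than $\eta_{-1}$.

We construct the homotopy skeleton by skeleton. Over an $i$-simplex $\tau$ it
will have the form
$$
\f_{y,t}=(1-E_\tau(y))\,c_*\f_y\ \oplus\ \theta_{y,t},
$$
where $\theta_{y,t}$ is a representation of $C(\Sigma)$ on the range of
$E_\tau(y)$ and
\begin{equation}\label{hyp}
\theta_{y,0}=\theta_{\tau,y},\qquad
\dist(\theta_{y,t},\theta_{\tau,y})<\eta_i,\qquad
[\theta_{y,1},E^\pm_\tau(y)]=0 .
\end{equation}
By (\ref{sandwich}) this implies all the assertions of the lemma.

At a vertex take $\theta_{y,1}$ from Lemma \ref{point} and join it with
$\theta_{y,0}$ inside the ball of radius $\eta_0/2$ about $\theta_{y,1}$.

Let $i\ge1$. For a face $\tau'$ of $\tau$ we have $E_{\tau'}(y)\le E_\tau(y)$.
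The difference is a sum of two spectral projections of $\f_y$, on which $Q_y$
equals $0$ and $1$ respectively. So over $\partial\tau$ the homotopy already
has the form required for $\tau$, with $\eta_{i-1}$ in place of $\eta_i$.
Take a vertex $v$ of $\tau$ and put $\theta^*=\theta_{v,1}$, regarded as a
representation on the range of $E_\tau(v)$. Then
$$
\dist(\theta_{\tau,y},\theta^*)<2\eta_{i-1}\quad(y\in\tau),\qquad
\dist(\theta_{y,t},\theta^*)<3\eta_{i-1}\quad(y\in\partial\tau).
$$
Both $\theta^*$ and $\theta_{y,1}$, $y\in\partial\tau$, split into two blocks
according to $E^\pm_\tau$. Extend each block of $\theta_{y,1}$ over $\tau$
within $\eta_i'$ of the corresponding block of $\theta^*$. Now $\theta_{y,t}$
is defined on the $i$-sphere $\partial(\tau\times[0,1])$ and takes values in
the $\eta_i'$-ball about $\theta^*$. Extend it over $\tau\times[0,1]$ within
$\eta_i/2$ of $\theta^*$. Since $\eta_i/2+2\eta_{i-1}\le\eta_i$, we get
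(\ref{hyp}).\q

\medskip\noindent
We can now finish the induction. Let $\f_y$, $y\in S^j$, lie in the
$\delta$-ball about $\psi$. Deform $\f_y$ radially to $c_*\f_y$, and then to
$\f_{y,1}$ by Lemma \ref{family}. After this deform the two blocks of
$\f_{y,1}$ radially in opposite directions. We arrive at the family
$$
\f_y'(f)=Q_y\,\f_{y,1}(f\circ c^+)+(1-Q_y)\,\f_{y,1}(f\circ c^-),
\qquad f\in C(X).
$$
If $\eta$ and $\delta$ are less than $\e/8$, all these deformations stay in
the $\e$-ball about $\psi$. Put also
$$
\psi'(f)=Q\,(c_*\psi)(f\circ c^+)+(1-Q)\,(c_*\psi)(f\circ c^-).
$$
Both $\f_y'$ and $\psi'$ lie in $R_n(Z')$, and $\dist(\psi',\psi)\le\e/4$.
Comparing the two formulas and using (\ref{conv}), we see that
$\dist(\f_y',\psi')$ is as small as we like, uniformly in $n$, $\psi$ and
$y$, once $\eta$ and $\delta$ are small enough. By property $(LC_k)$ of $Z'$
the family $\f_y'$ then contracts within $\e/4$ of $\psi'$. Hence the family
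$\f_y$ contracts in the $\e$-ball about $\psi$.\q

\bigskip\noindent
In particular, commuting $m$-tuples are uniformly locally path connected
exactly for $m\le3$ in the case of Hermitian contractions, for $m\le2$ in the
case of unitaries, and for $m=1$ in the case of normal contractions. Property
$(LC_0)$ is not a local property of $X$: a closed connected $3$-manifold has
it if and only if it is non-orientable.

\section{Example: the three-dimensional sphere}\label{example}

The obstruction that we use is a winding number of the kind introduced for
almost commuting unitaries by Exel and Loring \cite{el}. For a unitary matrix
$u$ and a matrix $v$ with $\norm{u-v}<1$ put
$$
w(u,v)=\frac1{2\pi}\,\mathrm{Im}\Tr\log(u^{-1}v).
$$
This is the increment of $\frac1{2\pi}\arg\det$ along any path from $u$ to
$v$ in the open unit ball about $u$. It is continuous in $(u,v)$, and it is
an integer if $\det u$ and $\det v$ are positive.

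Identify $S^3$ with $SU(2)$ and let $z\in M_2(C(S^3))$ be the identity
function. Maps defined on $C(X)$ are applied to matrix functions entrywise.

\begin{prop}\label{S3}
There are $\f_n,\psi_n\in R_{2n^2}(S^3)$ such that
$\dist(\f_n,\psi_n)\to0$ and $w(\f_n(z),\psi_n(z))=-1$ for all large $n$.
\end{prop}

\noindent
{\bf Proof.} Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and put
$s(v)=\sum_av_a\sigma_a$ for $v\in S^2$. Every point of $SU(2)$ has the form
$\exp(it\,s(v))$ with $0\le t\le\pi$. We call $t$ its latitude.

We start from the spin matrices, the standard almost commuting triple of
nonzero index \cite{choi,hl}. Let $n=2j+1\ge2$ and let $J_1,J_2,J_3\in M_n$
be the Hermitian generators of the irreducible representation of $su(2)$.
Thus $[J_1,J_2]=iJ_3$ and cyclically, and $\sum J_a^2=j(j+1)$. Put
$x_a=J_a/j$. The matrix $\sum_a\sigma_a\otimes x_a$ has the eigenvalue $1$
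with multiplicity $n+1$ and the eigenvalue $-1-1/j$ with multiplicity $n-1$.
Let $S$ be its sign. Then $\Tr S=2$.

As $n\to\infty$, the triples $x_a\oplus(-x_a)$ define a unital
$*$-homomorphism of $C(S^2)$ into $\prod M_{2n}/\bigoplus M_{2n}$. The image
of the Bott projection $(1+s)/2$ is represented by the projections
$(1+(S\oplus-S))/2$, which have rank $2n$. So the index is zero. By Theorem
\ref{sphere} there are $\theta_n\in R_{2n}(S^2)$ with
$\norm{\theta_n(s)-(S\oplus-S)}\to0$. Both matrices here are selfadjoint
unitaries, hence for large $n$
\begin{equation}\label{conj}
\theta_n(s)=W_n(S\oplus-S)W_n^*,\qquad W_n\text{ unitary},\quad
\norm{W_n-1}\to0 .
\end{equation}

Take $2n$ copies $H_0,\dots,H_{2n-1}$ of $\mathbf C^n$ and put
$\lambda=\pi/2n$. Let $\chi_l$ be the representation of $C(S^3)$ on
$H_l\oplus H_{l+1}$ obtained by placing $\theta_n$ on the sphere of latitude
$(l+1)\lambda$. Here the copy with the even number is taken as the first
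summand in (\ref{conj}). Pair the copies in two different ways:
$$
\f_n=\chi_0\oplus\chi_2\oplus\dots\oplus\chi_{2n-2},
$$
$$
\psi_n=\mathrm{ev}_{1}\oplus\chi_1\oplus\chi_3\oplus\dots\oplus\chi_{2n-3}
\oplus\mathrm{ev}_{-1},
$$
where the evaluations at the poles $1$ and $-1$ act on $H_0$ and on
$H_{2n-1}$. The copy $H_l$ has latitude $t_l$ in $\f_n$ and latitude $t_l'$
in $\psi_n$, and
$$
t_l'-t_l=-(-1)^l\lambda\qquad\text{for all } l .
$$
Put
$$
u=\bigoplus_l\exp\bigl((-1)^l\,it_lS\bigr),\qquad
u'=\bigoplus_l\exp\bigl((-1)^l\,it_l'S\bigr).
$$
Then $u^{-1}u'=\bigoplus_l\exp(-i\lambda S)$. Therefore
$\norm{u-u'}\le\lambda$ and
$$
w(u,u')=-\frac{2n\lambda\Tr S}{2\pi}=-1 .
$$

By (\ref{conj}), $\f_n(z)$ and $\psi_n(z)$ are conjugate to $u$ and $u'$ by
unitaries within $\norm{W_n-1}$ of $1$. So $\norm{\f_n(z)-\psi_n(z)}\to0$.
The entries of $z$ generate $C(S^3)$, hence $\dist(\f_n,\psi_n)\to0$. Deform
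the two conjugating unitaries to $1$ along short paths. Both determinants
remain equal to $1$, so $w$ remains an integer and does not change. Thus
$w(\f_n(z),\psi_n(z))=-1$.\q

\begin{prop}\label{general}
Let $X$ be a compact polyhedron with $\dim X\ge4$ or $H_3(X;\Z)\ne0$. Then
$X$ has neither property $(LC_0)$ nor property $(F_1)$.
\end{prop}

\noindent
{\bf Proof.} In both cases $X$ contains a connected three-dimensional
subcomplex $X_0$ carrying a nonzero integral $3$-cycle. If $\dim X\ge4$, one
can take the boundary of a $4$-simplex. Choose a $3$-simplex which enters the
cycle with a nonzero coefficient. Collapsing the complement of its interior
to a point gives a map $f:X_0\to SU(2)$ having degree $d\ne0$ on the cycle.

Let $\mathbf H\subset M_2$ be the real linear span of $SU(2)$, and extend $f$
to a continuous map $X\to\mathbf H$. Every matrix in $\mathbf H$ has a
nonnegative determinant. Therefore
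\begin{equation}\label{det}
\det\chi(f)\ge0\quad\text{for every matrix representation $\chi$ of } C(X).
\end{equation}

By Theorem \ref{segal} the cycle comes from a map $\gamma:S^3\to R_N(X_0)$.
After increasing $N$, the map $f_*\circ\gamma$ is homotopic to the $d$-th
power map $S^3\to S^3=R_1(S^3)\subset R_N(S^3)$. (If $X_0$ is a sphere, we can
simply take a homeomorphism for $f$ and its inverse for $\gamma$.) Regard
$\gamma$ as a $*$-homomorphism $C(X)\to M_N(C(S^3))$. Then $\gamma(f)$ is
homotopic to $z^d\oplus1$ through maps $S^3\to SU(2N)$. Put
$$
\Phi_n=\f_n\circ\gamma,\qquad\Psi_n=\psi_n\circ\gamma .
$$
These representations have spectra in $X_0$, and $\dist(\Phi_n,\Psi_n)\to0$.

Apply $\f_n$ and $\psi_n$ to the homotopy between $\gamma(f)$ and
$z^d\oplus1$. For large $n$ we get two uniformly close paths of unitaries of
determinant one. So
$$
w(\Phi_n(f),\Psi_n(f))=w(\f_n(z)^d,\psi_n(z)^d)=-d\ne0 .
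$$
By (\ref{det}) the function $\chi\mapsto w(\Phi_n(f),\chi(f))$ is continuous
and integer-valued on the set of representations $\chi$ with
$\norm{\chi(f)-\Phi_n(f)}<1$. It vanishes at $\Phi_n$. Hence every path from
$\Phi_n$ to $\Psi_n$ leaves this set, and $(LC_0)$ fails.

Finally, join $\Psi_n$ to $\Phi_n$ by a path of representations with spectra
in $X_0$. This is possible because $X_0$ is connected. Close the path by the
segment $(1-t)\Phi_n+t\Psi_n$. We get a loop $\alpha_y$ of unital positive
maps, each within $\dist(\Phi_n,\Psi_n)$ of a representation. For large $n$
the matrices $\alpha_y(f)$ are within $1/4$ of unitaries, and
$\det\alpha_y(f)$ winds $-d$ times around the origin. A loop of
representations $\chi_y$ with $\norm{\chi_y(f)-\alpha_y(f)}<1/2$ would give
the same winding number, which contradicts (\ref{det}). So $(F_1)$ fails.\q

\bigskip\noindent
Since $S^3\subset\mathbf R^4=\mathbf C^2$, the representations $\f_n$ and
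$\psi_n$ are commuting quadruples of Hermitian contractions, or commuting
pairs of normal contractions. Their distance tends to zero, while every
commuting path between them has diameter bounded below by a positive absolute
constant. Adding zero components gives the same conclusion for longer tuples.
So Theorem \ref{length} does not extend to any $m\ge4$, even if
$C\norm{A-B}$ is replaced by an arbitrary function of $\norm{A-B}$ tending to
zero at the origin.

\begin{thebibliography}{99}
{\small

\bibitem{bh}
{\sc R.~Bhatia, J.~A.~R.~Holbrook}: Short normal paths and spectral variation.
{\it Proc. Amer. Math. Soc.\/} {\bf 94} (1985), 377--382.

\bibitem{beek}
{\sc O.~Bratteli, G.~A.~Elliott, D.~E.~Evans, A.~Kishimoto}: Homotopy of a
pair of approximately commuting unitaries in a simple $C^*$-algebra.
{\it J. Funct. Anal.\/} {\bf 160} (1998), 466--523.

\bibitem{choi}
{\sc M.-D.~Choi}: Almost commuting matrices need not be nearly commuting.
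{\it Proc. Amer. Math. Soc.\/} {\bf 102} (1988), 529--533.

\bibitem{dn}
{\sc M.~Dadarlat, A.~N\'emethi}: Shape theory and (connective) $K$-theory.
{\it J. Operator Theory\/} {\bf 23} (1990), 207--291.

\bibitem{dav}
{\sc K.~R.~Davidson}: Almost commuting Hermitian matrices.
{\it Math. Scand.\/} {\bf 56} (1985), 222--240.

\bibitem{dk}
{\sc C.~Davis, W.~M.~Kahan}: The rotation of eigenvectors by a perturbation.
III. {\it SIAM J. Numer. Anal.\/} {\bf 7} (1970), 1--46.

\bibitem{elp}
{\sc S.~Eilers, T.~A.~Loring, G.~K.~Pedersen}: Morphisms of extensions of
$C^*$-algebras: pushing forward the Busby invariant.
{\it Adv. Math.\/} {\bf 147} (1999), 74--109.

\bibitem{es}
{\sc D.~Enders, T.~Shulman}: Almost commuting matrices, cohomology, and
dimension. arXiv:1902.10451.

\bibitem{el}
{\sc R.~Exel, T.~A.~Loring}: Almost commuting unitary matrices.
{\it Proc. Amer. Math. Soc.\/} {\bf 106} (1989), 913--915.

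\bibitem{hl}
{\sc M.~B.~Hastings, T.~A.~Loring}: Almost commuting matrices, localized
Wannier functions, and the quantum Hall effect.
{\it J. Math. Phys.\/} {\bf 51} (2010), 015214.

\bibitem{ks}
{\sc I.~Kachkovskiy, Yu.~Safarov}: Distance to normal elements in
$C^*$-algebras of real rank zero.
{\it J. Amer. Math. Soc.\/} {\bf 29} (2016), 61--80.

\bibitem{lin1}
{\sc H.~Lin}: Almost commuting selfadjoint matrices and applications.
{\it Fields Inst. Commun.\/} {\bf 13} (1997), 193--233.

\bibitem{lin2}
{\sc H.~Lin}: Approximate homotopy of homomorphisms from $C(X)$ into a simple
$C^*$-algebra. {\it Mem. Amer. Math. Soc.\/} {\bf 205} (2010), No 963.

\bibitem{lor}
{\sc T.~A.~Loring}: When matrices commute.
{\it Math. Scand.\/} {\bf 82} (1998), 305--319.

\bibitem{lv}
{\sc T.~A.~Loring, F.~Vides}: Local matrix homotopies and soft tori.
arXiv:1605.06590.

\bibitem{man}
{\sc V.~M.~Manuilov}: Diagonalizing operators over continuous fields of
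$C^*$-algebras. arXiv preprint, May 1996.

\bibitem{seg}
{\sc G.~Segal}: $K$-homology theory and algebraic $K$-theory.
{\it Lecture Notes in Math.\/} {\bf 575}, Springer, 1977, 113--127.

\bibitem{v1}
{\sc F.~Vides}: Dynamical deformation of toroidal matrix varieties.
arXiv:1506.07470.

\bibitem{v2}
{\sc F.~Vides}: Connecting commuting normal matrices. arXiv:1708.05777.

}
\end{thebibliography}

\end{document}
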